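\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\x}{\underline{x}}
\newcommand{\kk}{\underline{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}

\begin{document}

\title[Constellations in sparse products]{Constellations in dense subsets of sparse products over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S_1,\dots,S_d$ be arbitrary subsets of $\F_p^n$ of density at least $\exp(-n^c)$, with $n$ large. We show that every subset of $S_1\times\dots\times S_d$ of relative density $\delta$ contains a homothetic copy of every pattern in $\F_p^d$, where $c=c(p,d,\delta)>0$. No pseudorandomness is assumed. For these patterns the multidimensional Szemer\'edi theorem in the irreducible polynomials is therefore a consequence of density alone. The proof rests on a counting lemma that needs only upper bounds, an estimate for shifted products, and a lifting principle for varieties.
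\end{abstract}
\maketitle

\section{Introduction}

Green and Tao \cite{GT} proved that relatively dense sets of primes contain long arithmetic progressions, and Furstenberg and Katznelson \cite{FK1} proved that dense subsets of $\Z^d$ contain a homothetic copy of every finite set. These two statements were combined for corners by Magyar and Titichetrakun \cite{MT}, and for all configurations by Cook, Magyar and Titichetrakun \cite{CMT}, Tao and Ziegler \cite{TZ}, and Fox and Zhao \cite{FZ}. Each of these proofs, like L\^e's function field version of the Green--Tao theorem \cite{Le}, needs a linear forms condition for the primes or for a sieve majorant. In dimension one such information is now known to be superfluous: by a recent theorem of OpenAI \cite{OAI}, every subset of $\{1,\dots,N\}$ of density $\exp(-(\log N)^{c_k})$, with $N$ large, contains a $k$-term progression.

One would like to know whether it is also superfluous in higher dimensions. Does a relatively dense subset of $S^d$ contain all constellations whenever $S$ is as dense as the primes? For planar corners this follows from the bounds of Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS}. The analogue for similar copies of a simplex in high dimension follows from Lott, Magyar and Ponagandla \cite{LMP}. For general constellations the published density bounds are far too weak.

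The one-dimensional theorem does not settle the question. Applied to the sets $S\cap(S+h)$, it covers $S^2$ evenly by the diagonals of grids $\{(x+at,y+bt)\}_{a,b}$. It says nothing about the distribution of the points with $a\ne b$, and these might all avoid the given dense subset.

We answer the question in the finite field setting. Let $G=\F_p^n$. For $\x\in G^d$, $t\in G$ and $F\subseteq\F_p^d$ write
\[
\x+tF=\{(x_1+a_1t,\dots,x_d+a_dt):\ a\in F\}.
\]

\begin{thm}\label{main}
For every prime $p$, every $d\ge1$ and every $\delta>0$ there is a constant $C$ with the following property. Let $L\ge2$ and $n\ge L^C$, and let $S_1,\dots,S_d\subseteq G$ have density at least $e^{-L}$. If $A\subseteq S_1\times\dots\times S_d$ and $|A|\ge\delta|S_1|\cdots|S_d|$, then $\x+t\F_p^d\subseteq A$ for at least $\exp(-L^C)|G|^{d+1}$ pairs $(\x,t)$ with $t\ne0$.
\end{thm}

In the next statement relative densities are taken along the sets of polynomials of degree less than $n$.

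\begin{cor}\label{primes}
Let $\F$ be a finite field of characteristic $p$, let $S\subseteq\F[\tau]\setminus\{0\}$ and let $A\subseteq S^d$. Suppose that either
\begin{enumerate}
\item $S$ is the set of irreducibles and $A$ has positive relative upper density, or
\item $\sum_{f\in S}|\F|^{-\deg f}=\infty$ and $A$ has positive relative lower density.
\end{enumerate}
Then $A$ contains infinitely many sets $\x+t\F_p^d$ with $t\ne0$.
\end{cor}

We do not look for a pseudorandom majorant of $S$. Instead we cut $S$ into pieces, each of which looks random in \emph{every} direction of some large subspace. Since this property passes to smaller subspaces, it can be imposed on the $d$ factors one after another. Write $X_t=\{x:\ x+\F_pt\subseteq X\}$.

\begin{thm}\label{structure}
Let $L,M\ge2$ and $0<\eps<1$, and suppose that $n\ge(L+M+1/\eps)^{C(p)}$. Let $S\subseteq G$ have density at least $e^{-L}$. Then there are a subspace $U$ of dimension at least $M$ and an affine subspace $W=W+U$ such that $X=S\cap W$ has density $\sigma\ge e^{-L}/2$ in $W$, and
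\begin{align}
|X_t|&\ge(1-\eps)\sigma^p|W|&&\text{for all nonzero }t\in U,\label{one}\\
|X_t\cap X_{t'}|&\le(1+\eps)\sigma^{2p-1}|W|&&\text{for all linearly independent }t,t'\in U.\label{two}
\end{align}
\end{thm}

Section 2 derives lower bounds for counts from upper bounds. This principle is due to Kelley and Meka \cite{KM}, and was developed for graphs in \cite{KLM,FHHK}. Here their positivity argument is replaced by an inequality for vector-valued functions. Sections 3--5 follow the plan that \cite{OAI} uses for progression-free sets of integers. The ideas of comparing shifted products one degree at a time, of lifting an increment without increasing its number of equations, and of bounding these numbers in descending order of degree all come from that paper. We prove the finite field statements that we need, and use no result of \cite{OAI}. The quoted results are listed in the appendix; the deepest is Mili\'cevi\'c's quasipolynomial inverse theorem \cite{Mi2}.

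We do not obtain the analogue of Theorem \ref{main} in the integers. Also, the patterns in Corollary \ref{primes} have coefficients in $\F_p$ rather than $\F[\tau]$, and our exponent $C$ depends on $\delta$.

\subsection{Notation}
The prime $p$ is fixed, $s=p-1$, $e(a)=\exp(2\pi ia/p)$ and $[q]=\{1,\dots,q\}$. Averages and $L^q$ norms use the uniform probability measure. Constants may depend on $p$, and $\poly(r)$ denotes a quantity $(2+r)^{O(1)}$. A hypothesis $R\ge\poly(r)$ means that $R$ exceeds a suitable such quantity. Affine spaces are identified with vector spaces by choosing an origin.

If $P$ is a polynomial of degree at most $k$, its $k$-fold difference $d^kP(z_1,\dots,z_k)$ is a symmetric multilinear form. We have $|\E\, g\,e(P)|\le\|g\|_{U^{k+1}}$. If $\chi(z_1,\dots,z_k)$ is a product of $1$-bounded functions, each independent of some $z_i$, then the Gowers--Cauchy--Schwarz inequality gives
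\begin{equation}\label{box}
|\E_z\, g(z_1+\dots+z_k)\chi(z)|\le\|g\|_{U^k},\qquad
|\E_z\, e(d^kP(z))\chi(z)|\le\|e(P)\|_{U^k}.
\end{equation}

\section{Grid counts and a von Neumann inequality}

\begin{definition}
Let $b\ge2$ and let $q\ge4$ be even. A function $f:G\to[0,\infty)$ is \emph{$(b,q)$-flat} if $\E f=1$ and, for every $H\subseteq[q]^b$,
\[
\E_{h\in G^{b\times q}}\prod_{\omega\in H}f(h_{1,\omega_1}+\dots+h_{b,\omega_b})\le2 .
\]
\end{definition}

\begin{thm}\label{count}
Let $L,r\ge1$, $0<\eps<1$ and $q\ge C(p)(L+r)/\eps$. Let $0\in I\subseteq\F_p$ with $|I|=b\ge2$, and let $f_a\le e^L$ be $(b,q)$-flat for each $a\in I$. Then
\begin{enumerate}
\item[(i)] $\big|\E_x\prod_{a\in I}f_a(x+at)-1\big|\le\eps$ for all but a proportion $e^{-r}$ of $t\in G$;
\item[(ii)] $\E_xf_0(x)\prod_{a\in I\setminus\{0\}}f_a(x+at)f_a(x+at')\le1+\eps$ for all but a proportion $e^{-r}$ of $(t,t')\in G^2$.
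\end{enumerate}
\end{thm}

\begin{proof}
Enumerate $I=\{a_1,\dots,a_b\}$ in any order. For $z\in G^{b+1}$ put $t=\sum_{i\le b}z_i$ and $x=z_{b+1}-\sum_{i\le b}a_iz_i$, and let $\phi_i(z)=f_{a_i}(x+a_it)$. In the form $x+a_it$ the variable $z_i$, and no other, has coefficient zero.

We use two choices of a pair $A_1,A_2$. The first is $A_1=\phi_1$, $A_2=\phi_2$. The second takes values in $\R^2$:
\[
A_1=\tfrac14\big(3+\phi_1,\ \sqrt3(\phi_1-1)\big),\qquad A_2=\tfrac14\big(3+\phi_2,\ \sqrt3(1-\phi_2)\big).
\]
For the second choice
\begin{equation}\label{vectors}
\langle A_i(z),A_i(z')\rangle=\frac{3+\phi_i(z)\phi_i(z')}4,\qquad
\langle A_1,A_2\rangle=\frac{3+3\phi_1+3\phi_2-\phi_1\phi_2}8 .
\end{equation}
The first expression has positive coefficients, so flatness controls it. The negative coefficient in the second will give the lower bound.

For $2\le l\le b$ take one copy of $z_1,\dots,z_l$ and $q$ independent copies of each later variable. Let $z^\omega$ run over the $n_l=q^{b+1-l}$ resulting points, and put
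\[
M_l=\E\prod_\omega\big(\langle A_1,A_2\rangle\phi_3\cdots\phi_l\big)(z^\omega).
\]
We claim that, for both choices,
\begin{equation}\label{chain}
|M_l|\le(2e^L)^{(l-1)n_l/q}.
\end{equation}
For $l=2$ we have $M_2=\E\big\langle\E_{z_2}\bigotimes_\omega A_1(z^\omega),\ \E_{z_1}\bigotimes_\omega A_2(z^\omega)\big\rangle$. Expand the mean square of either vector, using \eqref{vectors} for the second choice. The result is a convex combination of the averages in the definition of flatness. Hence $|M_2|\le2$ by Cauchy--Schwarz.

For $l\ge3$ the function $F=\prod_\omega\phi_l(z^\omega)$ is independent of $z_l$, and $\E F\le2$, $F\le e^{Ln_l}$. The average over $z_l$ of the remaining factors has $q$-th moment $M_{l-1}$. As $q$ is even, H\"older's inequality gives
\[
|M_l|\le\|F\|_{q/(q-1)}M_{l-1}^{1/q}\le2e^{Ln_l/q}M_{l-1}^{1/q}.
\]
Since $n_{l-1}=qn_l$ and $n_l\ge q$, this proves \eqref{chain}.

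For $J\subseteq I$ let $c_J(t)=\E_x\prod_{a\in J}f_a(x+at)$, so that $c_J=1$ when $|J|\le1$. Put $\eps_0=9^{-p}\eps$. The constant $1$ is flat, so we may replace $f_a$ by $1$ for $a\notin J$. Now \eqref{chain} with $l=b$ bounds a $q$-th moment in $t$. By Markov's inequality, all but a proportion $O(e^{pL}(1+\eps_0)^{-q})\le e^{-r}$ of $t$ satisfy
\[
c_I\le1+\eps_0,\qquad
3\big(c_{J\setminus\{a,a'\}}+c_{J\setminus\{a\}}+c_{J\setminus\{a'\}}\big)-c_J\le8(1+\eps_0)
\]
for all $J$ and all distinct $a,a'\in J$. Induction on $|J|$ gives $c_J\ge1-(9^{|J|}-1)\eps_0$, and (i) follows.

The $q$-th moment of the quantity in (ii) is $\E_{x_1,\dots,x_q}F_0Y^2$, where
\[
F_0=\prod_{i\le q}f_0(x_i),\qquad Y=\E_t\prod_{i\le q}\prod_{a\in I\setminus\{0\}}f_a(x_i+at).
\]
If $b=2$ then $\E Y^q\le2$ by flatness. If $b\ge3$, order $I$ so that $a_b=0$; then $\E Y^q=M_{b-1}$ for the first choice of $A_1,A_2$. In both cases $\|Y\|_q\le(2e^L)^{b}$. Also $\|F_0\|_{q/(q-2)}\le e^{2L}$. The moment is therefore $e^{O(L)}$, and Markov's inequality gives (ii).
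\end{proof}

\begin{remark}\label{btwo}
When $b=2$, the proof of (i) uses flatness only through $\E f_a=1$ and $\|f_a\circ f_a\|_q^q\le2$, where $f\circ f(w)=\E_xf(x)f(x+w)$.
\end{remark}

\section{The shift estimate}

We write $f\preceq_{j,r}f'$ if
\[
\E f\1_V\le\E f'\1_V+e^{-r}
\]
whenever $V$ is the common zero set of at most $r$ polynomials of degree at most $j$. For $j=0$ this concerns only $V=G$. The aim of this section is the following.

\begin{thm}\label{shift}
Let $0\le j<s$, $r\ge2$, $0<\eps<1$ and $R\ge\poly(r+1/\eps)$. Let $f,f':G\to[0,2]$ satisfy $f\preceq_{j+1,R}f'$, and let $J:G\to[0,1]$. Then for all but a proportion $e^{-r}$ of $h\in G$,
\[
f(\cdot+h)J\ \preceq_{j,r}\ (1+\eps)f'(\cdot+h)J .
\]
\end{thm}

\subsection{The linear case}
A subset of density $\sigma$ of an affine space is \emph{$(\beta,R)$-spread} if its density is at most $(1+\beta)\sigma$ on every affine subspace of codimension at most $R$. The next lemma is due to Kelley and Meka \cite{KM}.

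\begin{lem}\label{km}
Given $r\ge2$ and $0<\eps<1$, there are $R,1/\beta\le\poly(r+1/\eps)$, with $\beta<1/2$, such that the following holds. Let $X,Y\subseteq G$ be $(\beta,R)$-spread, of density at least $e^{-r}$. Let $\nu$ be the density function of $x+y$ for independent uniform $x\in X$, $y\in Y$. Then $|\nu-1|\le\eps$ outside a set of density $e^{-r}$.
\end{lem}

\begin{proof}
Take $q$ as in Theorem \ref{count} with $L=r$, and let $\beta=1/8q$. Let $\sigma$ be the density of $X$ and $f=\1_X/\sigma$. By Remark \ref{btwo}, applied to $-X$ and $Y$, and by symmetry, it suffices to show that $\|f\circ f\|_q\le1+4\beta$.

Suppose not. Choose $l\ge q$, $l\le\poly(q)$, with $(1+2\beta)^l\le\frac\beta8(1+4\beta)^l$. Let $Z=\{f\circ f>1+2\beta\}$, and let $X'$ be the intersection of $l$ random translates of $X$. Two points $x,y$ both lie in $X'$ with probability $\sigma^{2l}(f\circ f)(x-y)^l$, so
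\[
\E\,\E_{x,y}\1_{X'}(x)\1_{X'}(y)\big(\beta/4-\1_{x-y\notin Z}\big)\ge\beta\sigma^{2l}/8 .
\]
Thus some $X'$ has density at least $\sigma^l/2$ and has all but a proportion $\beta/4$ of its differences in $Z$. Theorem \ref{ap}, with error $\beta/4$, gives a subspace $V$ of codimension $\poly(r+q)$ such that
\[
\E_{x,y\in X'}\E_{v\in V}(f\circ f)(x-y+v)\ge(1+2\beta)(1-\beta/2)>1+\beta .
\]
But $f$, and hence $f\circ f$, has average at most $1+\beta$ on each coset of $V$. This is a contradiction.
\end{proof}

The partition in the next proof is of the kind used in \cite{JLLOS}.

\begin{lem}\label{rect}
Let $f,f':G\to[0,2]$ satisfy $f\preceq_{1,R}f'$ with $R\ge\poly(r+1/\eps)$. Then for all $X,Y\subseteq G$,
\[
\E_{x,y}\1_X(x)\1_Y(y)\big(f-(1+\eps)f'\big)(x+y)\le e^{-r}.
\]
\end{lem}

\begin{proof}
Let $\theta=e^{-r}/100$. We may assume that $X,Y$ have density at least $\theta$. Put $k=\lceil\log_2(1/\theta)\rceil$ and $r_1=(2k+1)\log(1/\theta)$. Let $3\beta$ and $R_1$ be the parameters supplied by Lemma \ref{km} for $r_1+r+5$ and $\eps/3$. Call a rectangle \emph{good} if its sides lie in cosets of one subspace, and are $(3\beta,R_1)$-spread and of density at least $e^{-r_1}$ there.

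Repeated density increments show that a set of density at least $e^{-r_1}$ is $(\beta',R')$-spread, with no smaller density, on an affine subspace of codimension at most $2r_1R'/\beta'$. We may remove such pieces one at a time until the density falls below a given threshold. We call this \emph{exhausting} the set.

Consider a rectangle $X\times Y$ whose sides have density at least $\eta\ge\theta^{2k-1}$ in cosets of a subspace. Put $R_2=2r_1R_1/\beta$, and proceed as follows.
\begin{enumerate}
\item Exhaust $X$, down to density $\theta\eta$, by $(\beta^2,R_1+R_2)$-spread pieces.
\item For each piece $X_1$, of density $\sigma$ in a coset of $V_1$, exhaust the part of $Y$ in each coset of $V_1$, down to density $\theta\eta$, by $(\beta,R_1)$-spread pieces.
\item For each of these pieces $Y_2$, lying in a coset of $V_2\subseteq V_1$, split $X_1$ along the cosets of $V_2$.
\end{enumerate}
In (3) every part has density at most $(1+\beta^2)\sigma$. Hence the parts of density less than $(1-\beta)\sigma$ make up a proportion at most $\beta\le1/2$ of $X_1$. Every other part forms a good rectangle with $Y_2$. Discard the parts of density less than $\theta\sigma$. In total we have discarded a proportion at most $3\theta$ of $X\times Y$. The rectangles still to be treated cover at most half of it, and their sides have density at least $\theta^2\eta$.

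After $k$ rounds, the original rectangle has been partitioned into good rectangles of codimension $\poly(r+1/\eps)$ and a set of measure at most $7\theta$. On a good rectangle $x+y$ lies in a coset $K$, and has density function $\nu\le e^{r_1}$ there. By Lemma \ref{km} and the hypothesis,
\begin{gather*}
\E_Kf\nu\le(1+\eps/3)\E_Kf+2e^{-r-5},\qquad\E_Kf\le\E_Kf'+e^{-r-5},\\
(1-\eps/3)\E_Kf'\le\E_Kf'\nu+2e^{-r-5}.
\end{gather*}
Thus $\E_Kf\nu\le(1+\eps)\E_Kf'\nu+e^{-r}/2$. Now sum over the rectangles.
\end{proof}

\subsection{Proof of Theorem \ref{shift}}
For $j=0$, write $J$ as an average of indicator functions and apply Lemma \ref{rect}, with $2r$ in place of $r$, taking $Y$ to be the set of exceptional $h$.

Let $j\ge1$ and assume the case $j-1$. We may take $r$ to be an integer. Here \emph{large} means at least $e^{-\poly(r)}$. Put $g=f-(1+\eps)f'$. If the conclusion fails, then for a proportion at least $e^{-r}$ of $h$ there is a map $P_h:G\to\F_p^r$ of degree at most $j$ with
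\[
\E_xg(x+h)J(x)\1_{P_h(x)=0}=p^{-r}\sum_{\gamma\in\F_p^r}\E_xg(x+h)J(x)e(\gamma\cdot P_h(x))>e^{-r}.
\]
Call $\gamma$ relevant if its term has modulus at least $e^{-r}/2$. Restricting the sum to the span of the relevant $\gamma$ loses at most $e^{-r}/2$. Choose a basis of this span consisting of relevant vectors, and replace $P_h$ by the corresponding combinations $P_{h,1},\dots,P_{h,\ell}$. After fixing $\ell\le r$ by pigeonholing, we have for a large proportion of $h$
\begin{equation}\label{rel}
\E_xg(x+h)J(x)\1_{P_h(x)=0}\ge\frac{e^{-r}}2,\qquad
|\E_xg(x+h)J(x)e(P_{h,i}(x))|\ge\frac{e^{-r}}2\quad(i\le\ell).
\end{equation}

Decompose $g=\sum c_Qe(Q)+g_1+g_2$ by Lemma \ref{dec}, in degree $j+1$. By Cauchy--Schwarz,
\[
\E_h\|g_2(\cdot+h)J\|_{U^{j+1}}^{2^{j+1}}\le\|g_2\|_{U^{j+2}}^{2^{j+1}} .
\]
So we can arrange, with $\sum|c_Q|\le e^{\poly(r)}$, that for at least half of our $h$ the functions $g_1,g_2$ contribute at most $e^{-r}/4$ to each correlation on the right of \eqref{rel}. Lemma \ref{select} now gives $Q_1,\dots,Q_\ell$ of degree at most $j+1$ and a large $\eta$ such that, for a large proportion of $h$ and all $i$,
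\[
|\E\,Je(Q_i)\,e(P'_{h,i})|\ge\eta,\qquad\text{where }P'_{h,i}(x)=P_{h,i}(x)+Q_i(x+h)-Q_i(x).
\]

The polynomials $P'_{h,i}$ have degree at most $j$. For each $i$ choose a maximal subfamily in which any two members satisfy $|\E\,e(P-P')|<\eta^2/2$. If it has $K$ members, Cauchy--Schwarz gives $K^2\eta^2\le K+K^2\eta^2/2$, so $K\le2\eta^{-2}$. By pigeonholing, there are fixed polynomials $Q_i'$ of degree at most $j$ with $|\E\,e(P'_{h,i}-Q_i')|\ge\eta^2/2$ for all $i$ and a large proportion of $h$. By Theorem \ref{rank}, all the $P'_{h,i}-Q'_i$ are functions of a tuple $D_h$ of $\poly(r)$ polynomials of degree at most $j-1$.

Write $Q=(Q_i)$ and $Q'=(Q_i')$. Then $\{P_h=0\}$ is a disjoint union of at most $e^{\poly(r)}$ sets
\[
\{x:\ Q(x+h)=c,\ (Q+Q')(x)=c',\ D_h(x)=c''\}.
\]
One of them makes a large positive contribution to the first average in \eqref{rel}. We may fix $c$ and $c'$ for a large proportion of $h$. Since $f\1_{Q=c}\preceq_{j,R-r}f'\1_{Q=c}$, this contradicts the case $j-1$, applied with $J\1_{Q+Q'=c'}$ in place of $J$ and $\poly(r)$ in place of $r$. \qed

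\begin{cor}\label{flat}
Let $q\ge4$ be even, $\eps=q^{-p}/10p$ and $R\ge\poly(L+q)$. If $X\subseteq G$ has density $\sigma\ge e^{-L}$ and $\1_X\preceq_{s,R}(1+\eps)\sigma$, then $\1_X/\sigma$ is $(p,q)$-flat.
\end{cor}

\begin{proof}
Suppose that $F_1,\dots,F_q:G\to[0,1]$ satisfy $F_l\preceq_{j+1,R'}\lambda_l$, with constants $\lambda_l\le2$ and $R'\ge\poly(r+q)$. Use Theorem \ref{shift} to replace the factors one at a time, taking $J$ to be the product of the later factors. This shows that
\begin{equation}\label{prod}
\prod_{l\le q}F_l(\cdot+h_l)\preceq_{j,r}(1+\eps)^q\lambda_1\cdots\lambda_q
\end{equation}
for all but a proportion $e^{-r}$ of $(h_1,\dots,h_q)$.

Apply \eqref{prod} $s$ times. At stage $i$, slice each $H\subseteq[q]^i$ according to its last coordinate and take a union bound over $H$. For $R\ge\poly(r+q)$ we find that, outside a set of $h$ of measure $e^{-r}$,
\[
\prod_{\omega\in H}\1_X(\cdot+h_{1,\omega_1}+\dots+h_{i,\omega_i})\preceq_{s-i,r}(1+\eps)^{(i+1)q^i}\sigma^{|H|}\qquad(H\subseteq[q]^i,\ i\le s).
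\]
For $H\subseteq[q]^p$ the average over $h_{p,1},\dots,h_{p,q}$ factors into the means of $q$ such functions with $i=s$. Taking $r=\poly(L+q)$ large enough, the average in the definition of flatness is at most $(1+\eps)^{pq^p}+1/2\le2$.
\end{proof}

\section{Lifting principle}

A polynomial map has \emph{type} $\kk=(k_1,\dots,k_s)$ if it has $k_i$ components labelled $i$, each of degree at most $i$. Its zero set is a \emph{variety of type $\kk$}. Put $|\kk|=\sum k_i$. A set $S$ is \emph{$a$-dense} on $V$ if $V\ne\emptyset$ and $|S\cap V|\ge a|V|$. By Warning's theorem \cite{Wa}, a nonempty variety of type $\kk$ has density at least $p^{-s|\kk|}$.

\subsection{Random subspaces of a variety}
Fix $1\le j\le s$, an integer $m\ge p$, and a map $B:G\to\F_p^u$ of degree at most $j$. Let $V=\{B=0\}$ and $N=u\binom{m+j}j$. Throughout this section assume that
\begin{equation}\label{high}
\|e(\gamma\cdot B)\|_{U^j}\le p^{-2(N+m)}\qquad\text{for all }\gamma\in\F_p^u\setminus\{0\}.
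\end{equation}
For $z\in G^{m+1}$ consider the affine map $Ty=z_0+y_1z_1+\dots+y_mz_m$ on $\F_p^m$, and expand $B(Ty)=\sum_{|\beta|\le j}y^\beta B_\beta(z)$. As $j<p$, the image of $T$ lies in $V$ exactly when all $B_\beta(z)$ vanish. The indicator of this event is
\[
p^{-N}\sum_\gamma e(\Phi_\gamma(z)),\qquad\Phi_\gamma=\sum_\beta\gamma_\beta\cdot B_\beta .
\]
We write $\E_T$ for the average over maps with image in $V$. Let $\Gamma_k$ be the set of $\gamma$ with $\gamma_\beta=0$ unless $\beta$ is supported in $[k]$. For $k\le p$ we have $|\Gamma_k|=p^{O(u)}$.

\begin{lem}\label{sample}
If $\gamma\ne0$ and $P(z)$ has degree less than $j$, then $|\E_ze(\Phi_\gamma+P)|\le p^{-2(N+m)}$. For every function $\Psi(z_0,\dots,z_k)$,
\begin{equation}\label{marg}
\E_T\Psi=\sum_{\gamma\in\Gamma_k}\E_z\Psi\,e(\Phi_\gamma)+O(p^{-m}\|\Psi\|_\infty).
\end{equation}
The probability that $T$ is not injective is at most $2p^{N+m}/|G|$.
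\end{lem}

\begin{proof}
Let $\gamma_\beta\ne0$ and put $\beta_0=j-|\beta|$. Add to each $z_i$ a sum of $\beta_i$ new variables, using $v_1,\dots,v_j$ in all. The degree $j$ part of $B_{\beta'}$ is homogeneous of degree $\beta_i'$ in each $z_i$. Hence the terms of $\Phi_\gamma+P$ that involve all the new variables add up to $d^j(\gamma_\beta\cdot B)(v_1,\dots,v_j)$. The first claim follows from \eqref{box} and \eqref{high}.

In particular, the event on which we condition has probability $p^{-N}(1+\xi)$ with $|\xi|\le p^{-m}$. This gives the last claim, since $z_1,\dots,z_m$ are dependent with unconditional probability at most $p^m/|G|$.

If $\gamma\notin\Gamma_k$, apply Cauchy--Schwarz to remove $\Psi$, duplicating $z_{k+1},\dots,z_m$. Then repeat the argument above with a $\beta$ not supported in $[k]$. This gives $|\E_z\Psi e(\Phi_\gamma)|\le p^{-N-m}\|\Psi\|_\infty$, and summing over $\gamma$ proves \eqref{marg}.
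\end{proof}

The law of $T$ is invariant under affine automorphisms of $\F_p^m$, and a proportion $O(p^{-m})$ of the $k$-dimensional cubes in $\F_p^m$ are degenerate. Hence, for $k\le p$ and with $\mathcal C$ denoting complex conjugation,
\begin{align}
\E_T\E_yg(Ty)&=p^u\,\E\,g\1_V+O(p^{-m}\|g\|_\infty),\label{point}\\
\E_T\|g\circ T\|_{U^k}^{2^k}&=\sum_{\gamma\in\Gamma_k}\E_z\,e(\Phi_\gamma)\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}g\Big(z_0+\sum_i\omega_iz_i\Big)+O(p^{-m}\|g\|_\infty^{2^k}).\label{cube}
\end{align}
Here and below $g\circ T$ is the composition. For $F$ on $\F_p^m$ let $\|F\|_{(i)}=\max_{\deg P\le i}|\E\,Fe(P)|$.

\begin{lem}\label{model}
Let $0\le i\le s$, $r\ge2$ and $m\ge\poly(r+u)$. For every $1$-bounded $g$ on $G$ there is a function $g'=\sum_{\deg Q\le i}c_Qe(Q)$ such that
\[
\sum|c_Q|\le e^{\poly(r+u)},\qquad\E_T\|(g-g')\circ T\|_{(i)}\le e^{-r}.
\]
\end{lem}

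\begin{proof}
For $i=s$ write $g=g'+g_1+g_2$ by Lemma \ref{dec}, in degree $s$ and with parameters $r_1\le r_2$. By \eqref{point}, $g_1$ contributes at most $p^ue^{-r_1}+O(p^{-m}\|g_1\|_\infty)$. Each monomial of $\Phi_\gamma$ misses one of $z_1,\dots,z_p$, so \eqref{cube} and \eqref{box} give
\[
\E_T\|g_2\circ T\|_{U^p}^{2^p}\le e^{2^pr_1}\big(p^{O(u)}e^{-r_2}+O(p^{-m})\big).
\]
It suffices to choose $r_1$, then $r_2$, of size $O(r+u)$.

Now suppose that $i\ge1$ and that $g'$ has been found in degree $i$, with error $e^{-r}/2$ and $\sum|c_Q|\le K$. To pass to degree $i-1$, delete every $Q$ with $\E_T\|e(Q\circ T)\|_{U^i}\le e^{-r}/2K$. This adds at most $e^{-r}/2$ to the error in $\|\cdot\|_{(i-1)}$. For each remaining $Q$, \eqref{cube} provides $\gamma\in\Gamma_i$ with
\[
\big|\E_z\,e\big(\pm d^iQ(z_1,\dots,z_i)+\Phi_\gamma(z)\big)\big|\ge e^{-\poly(r+u)} .
\]
If $i<j$ then $\gamma=0$ by Lemma \ref{sample}. If $i>j$, no term of $\Phi_\gamma$ involves all of $z_1,\dots,z_i$. If $i=j$, the terms that do so add up to $d^j(\gamma'\cdot B)$ for some $\gamma'\in\F_p^u$. In each case \eqref{box} gives
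\[
\|e(Q-\gamma''\cdot B)\|_{U^i}\ge e^{-\poly(r+u)}
\]
for some $\gamma''$, which is zero unless $i=j$. By Theorem \ref{rank}, $Q$ agrees on $V$ with a function of $\poly(r+u)$ polynomials of degree at most $i-1$. Expand $e(Q)$ in the characters of these polynomials. Since $T$ maps into $V$, this gives the required function in degree $i-1$.
\end{proof}

\subsection{Lifting a variety}
The point of the next theorem is that the type of the variety does not change. Many auxiliary polynomials appear in the proof, but they are substituted into the original equations rather than added as new ones.

\begin{thm}[Lifting principle]\label{lift}
Let $r\ge2$, $a\ge e^{-r}$, $u+|\kk|\le r$ and $m\ge\poly(r)$. Suppose that, with probability at least $e^{-r}$, the set $T^{-1}S$ is $a$-dense on some variety of type $\kk$ in $\F_p^m$. Then $S$ is $(1-e^{-r})a$-dense on $V\cap V'$ for some variety $V'\subseteq G$ of type $\kk$.
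\end{thm}

\begin{proof}
Let $g=\1_S-(1-e^{-r})a$, and let \emph{large} mean at least $e^{-\poly(r)}$. We prove the following for $i=s,s-1,\dots,0$.

\smallskip\noindent
$(*_i)$ There are $\poly(r)$ variables $v$, with weights in $[i]$, and a polynomial map $\Theta(x,v)$ with $k_l$ components of weighted degree at most $l$ for each $l$, where the coordinates of $x\in G$ have weight $1$, such that the following holds. With large probability there is a polynomial map $P_T$ on $\F_p^m$, the degrees of whose components are at most the weights of the corresponding variables, for which
\begin{equation}\label{score}
\E_y\,g(Ty)\1_{\Theta(Ty,P_T(y))=0}\ge\eta,
\end{equation}
where $\eta$ is large.

\smallskip
The hypothesis and Warning's theorem give $(*_s)$ with $\Theta(x,v)=v$. Assume $(*_i)$ with $i\ge1$, and let $\nu$ be the number of variables. Write $v=(v',v'')$, where $v'$ consists of the variables of weight $i$, and accordingly $P_T=(P_T',P_T'')$. Expand
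\[
g(x)\1_{\Theta(x,v)=0}=\sum_{\xi,\zeta}g_{\xi,\zeta}(x)e(\xi\cdot v'+\zeta\cdot v''),\qquad|g_{\xi,\zeta}|\le1 .
\]
Call $\xi$ relevant for $T$ if, for some $\zeta$,
\begin{equation}\label{relT}
\big|\E_y\,g_{\xi,\zeta}(Ty)\,e(\xi\cdot P'_T(y)+\zeta\cdot P''_T(y))\big|\ge\eta p^{-\nu}/2 .
\end{equation}
Let $\xi_1,\dots,\xi_\ell$ be relevant vectors forming a basis of the span $\Xi$ of all relevant vectors, with witnesses $\zeta_1,\dots,\zeta_\ell$.

Averaging over translations of $v'$ by $\Xi^\perp$ removes precisely the terms with $\xi\notin\Xi$. It therefore decreases the left side of \eqref{score} by at most $\eta/2$. The averaged function depends on $v'$ only through the numbers $\xi_l\cdot v'$. Choose vectors $w_1,\dots,w_\ell$ dual to $\xi_1,\dots,\xi_\ell$. Then for some $w_0\in\Xi^\perp$, \eqref{score} holds with $\eta/2$ in place of $\eta$ when $P'_T$ is replaced by
\[
w_0+\sum_{l\le\ell}(\xi_l\cdot P'_T)\,w_l .
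\]
There are $e^{\poly(r)}$ possibilities for the vectors $\xi_l,\zeta_l,w_l$, so we may fix them on a set of $T$ of large probability.

Apply Lemma \ref{model} in degree $i$ to each $g_{\xi_l,\zeta_l}$. By Markov's inequality, we can choose the accuracy so that all $\ell$ errors are at most $\eta p^{-\nu}/4$ for half of the remaining $T$. By \eqref{relT} and Lemma \ref{select}, there are polynomials $Q_1,\dots,Q_\ell$ on $G$ of degree at most $i$ such that, with large probability, all the means
\[
\big|\E\,e(Q_l\circ T+\xi_l\cdot P'_T+\zeta_l\cdot P''_T)\big|
\]
are large. For such $T$, Theorem \ref{rank} gives
\[
\xi_l\cdot P'_T=-Q_l\circ T+\sum_{b=1}^{i-1}\sum_{c=1}^{\rho}D_{lbc}D'_{lbc}+D''_l .
\]
Here $\deg D_{lbc}\le b$, $\deg D'_{lbc}\le i-b$ and $\deg D_l''\le i-1$. These polynomials depend on $T$, but by adding zero terms we may take $\rho=\poly(r)$ independent of $T$.

Introduce a variable of the corresponding weight for each of them, and substitute into $\Theta$
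\[
v'=w_0+\sum_{l\le\ell}\Big(-Q_l(x)+\sum_{b,c}D_{lbc}D'_{lbc}+D''_l\Big)w_l .
\]
The right side has weighted degree at most $i$, so $(*_{i-1})$ holds. When $i=1$ the $D_l''$ are constants, and we fix their values by pigeonholing instead of introducing variables.

Finally, $(*_0)$ gives a variety $V'=\{\Theta=0\}$ of type $\kk$ such that $\psi=g\1_{V'}$ satisfies $\E_y\psi(Ty)\ge\eta$ with large probability $\kappa$. Lemma \ref{model} with $i=0$ gives a constant $c$, which we may take real, with $\E_T|\E_y\psi(Ty)-c|\le\kappa\eta/4$. Hence $c\ge3\eta/4$ and $\E_T\E_y\psi(Ty)\ge\eta/2$. By \eqref{point}, $\E\,g\1_{V\cap V'}>0$, as required.
\end{proof}

\section{Local uniformity lemma}

\begin{thm}\label{uniform}
Let $L,M,R\ge2$, $0<\eps<1$ and $n\ge\poly(L+M+R+1/\eps)$. Let $S\subseteq G$ have density at least $e^{-L}$. Then there is an affine subspace $W$ of dimension at least $M$ on which $S$ has density $\sigma\ge e^{-L}/2$ and on which $\1_S\preceq_{s,R}(1+\eps)\sigma$.
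\end{thm}

\begin{proof}
Suppose that there is no such $W$. We may take $R$ to be an integer. Let $\Lambda=L+M+R+1/\eps+C(p)$, with $C(p)$ sufficiently large, and let $\theta=1-e^{-\Lambda}$. Write $k_{\ge j}=k_j+\dots+k_s$.

\medskip\noindent\textbf{Step 1.}
We prove the following by downward induction on $j\in[s+1]$. Let $W$ be an affine subspace, let $\kk$ be a type with $k_i=0$ for $i<j$, and let $\dim W\ge\poly(\Lambda+k_{\ge j})$. Suppose that $S$ is $a$-dense on a variety of type $\kk$ in $W$, and that $a'=\theta^{2(s+1-j)}a\ge e^{-L}/2$. Then one of the following holds in $W$.
\begin{enumerate}
\item[(A)] $S$ is $(1+\eps)a'$-dense on a variety whose type is obtained from $\kk$ by adding $R$ to $k_s$.
\item[(B$_l$)] For some $l\ge j$, $S$ is $a'$-dense on a variety whose type is obtained by subtracting $1$ from $k_l$ and, if $l>1$, adding $\Delta_l(\Lambda+k_{\ge l})$ to $k_{l-1}$.
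\end{enumerate}
Here each $\Delta_l$ is a fixed increasing integer-valued function of polynomial growth.

For $j=s+1$ the variety is $W$ itself, and (A) follows from our supposition. Let $j\le s$. Write the variety as $V\cap V_1$, where $V=\{B=0\}$ is defined by the $u=k_j$ equations labelled $j$, and $V_1$ by the others. Choose $m=\poly(\Lambda+k_{\ge j})$ sufficiently large.

Suppose first that \eqref{high} fails. By Theorem \ref{rank}, a nonzero combination $\gamma\cdot B$ is a function of $\poly(m)$ polynomials of degree at most $j-1$. After a change of basis, $\gamma\cdot B$ is one of the components of $B$. Split $V\cap V_1$ according to the values of these polynomials. On each nonempty part the equation $\gamma\cdot B=0$ is redundant, and $S$ is $a$-dense on one of the parts. This gives (B$_j$) and determines $\Delta_j$, since a type may be padded with zero polynomials.

Suppose next that \eqref{high} holds. By Warning's theorem,
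\[
\E_W(\1_S-\theta a)\1_{V_1}\1_V\ge e^{-\Lambda}a\,p^{-s|\kk|}.
\]
By \eqref{point} and Lemma \ref{sample}, with probability at least $e^{-O(\Lambda+|\kk|)}$ the map $T$ is injective and $T^{-1}S$ is $\theta a$-dense on $T^{-1}V_1$. Apply the case $j+1$ to the image of $T$. There are at most $s$ alternatives, so one of them occurs with probability at least $e^{-O(\Lambda+|\kk|)}$. It specifies a type of size $\poly(\Lambda+k_{\ge j+1})$. Theorem \ref{lift}, with $r=\poly(\Lambda+k_{\ge j})$, lifts this alternative to $W$, restores the equations $B=0$, and loses at most one more factor $\theta$. This completes the induction.

\medskip\noindent\textbf{Step 2.}
Starting from the variety $G$, apply Step 1 repeatedly with $W=G$ and $j=1$. Stop when (A) has occurred $K=\lceil2(L+1)/\eps\rceil$ times.

At most $KR$ equations are ever added with label $s$. So (B$_s$) occurs at most $KR$ times, and at most $\poly(\Lambda)$ equations are ever added with label $s-1$. Continuing downwards through the $s$ labels, we see that the number of steps and the sizes of all types are at most $\poly(\Lambda)$. In particular $n\ge\poly(\Lambda)$ suffices at every step, and the product of all the factors $\theta$ is at least $1/2$. The process therefore does reach the $K$-th occurrence of (A). At that point $S$ has density at least $(1+\eps)^Ke^{-L}/2>1$ on a nonempty set, which is impossible.
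\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
We may take $M$ to be an integer. Let $r=2M\log p+2$, and take $q$ as in Theorem \ref{count}, with $L+1$ in place of $L$. Theorem \ref{uniform} and Corollary \ref{flat} give $W$, of dimension at least $M+2$, on which $\1_X/\sigma$ is $(p,q)$-flat. By Theorem \ref{count} with $I=\F_p$, each of \eqref{one} and \eqref{two} fails for a proportion at most $e^{-r}$ of the directions, or pairs of directions, in $W$.

Let $U$ be the image of a random linear map from $\F_p^M$ to the direction space of $W$. Each nonzero vector, and each independent pair, has uniformly distributed image. The probability that the map is not injective, or that \eqref{one} or \eqref{two} fails in $U$, is at most $p^{-2}+2p^{2M}e^{-r}<1$.
\end{proof}

\section{Proof of the main result}

In this section constants may also depend on $d$.

\subsection{Adding one direction}

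\begin{lem}\label{step}
Let $L,M\ge2$, $0<\eta<1/2$ and $n\ge\poly(L+M+1/\eta)$. Let $S_1,\dots,S_d\subseteq G$ have density at least $e^{-L}$, and let $\phi:\prod S_i\to[0,1]$ have mean $\alpha$. Then there are a subspace $U$ of dimension at least $M$, a nonzero $t\in U$, and sets $S_i'=S_i'+t\subseteq S_i$ such that
\begin{enumerate}
\item each $S_i'$ lies in a coset of $U$, and has density at least $(\eta e^{-L})^{O(1)}$ there;
\item the mean of $\phi$ on $\prod S_i'$ is at least $\alpha-\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\eps=c\eta^2$ with $c$ small, and put $L'=L+\log(1/\eps)$. Take $M_d=M+CL'$ with $C$ large, and $M_{i-1}=\poly(L'+M_i+1/\eps)$. We choose pieces $X^i\subseteq S_i$ and subspaces $G=U_0\supseteq U_1\supseteq\dots\supseteq U_d$, with $\dim U_i\ge M_i$, in turn.

Given $U_{i-1}$, apply Theorem \ref{structure} repeatedly in each coset of $U_{i-1}$, removing pieces from $S_i$ until the density of what remains there is below $e^{-L'}$. The pieces partition all but a proportion $\eps$ of $S_i$. So for one of them, $X^i$, the mean of $\phi$ on $X^1\times\dots\times X^i\times S_{i+1}\times\dots\times S_d$ is at least $\alpha-i\eps$. Let $U_i\subseteq U_{i-1}$, $W_i$ and $\sigma_i$ be the data attached to this piece.

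Put $U=U_d$. Then \eqref{one} and \eqref{two} hold on $U$ for all $d$ pieces. Let $\lambda=\prod\sigma_i^{p-1}$, and define a weight on $X=\prod X^i$ by
\[
w=\lambda^{-1}\,\E_{t\in U\setminus\{0\}}\1_{X^1_t\times\dots\times X^d_t}.
\]
By \eqref{one}, $\E_Xw\ge(1-\eps)^d$. By \eqref{two}, with the trivial bound for dependent pairs $t,t'$,
\[
\E_Xw^2\le(1+\eps)^d+O(\lambda^{-2}p^{-M_d})\le1+O(\eps).
\]
Therefore $\E_X|w-1|=O(\sqrt\eps)$. It follows that for some nonzero $t\in U$ the mean of $\phi$ on $\prod X^i_t$ is at least $\alpha-O(\sqrt\eps)$.

Finally split each $X^i_t\subseteq W_i$ along the cosets of $U$. The parts are $t$-invariant. By \eqref{one}, those of density less than $\eps\sigma_i^p$ make up a proportion $O(\eps)$ of $X_t^i$. On some product of the other parts $\phi$ has mean at least $\alpha-O(\sqrt\eps)\ge\alpha-\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
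Let $m=m(p,d,\delta/2)$ be given by Theorem \ref{dhj}, and let $\eta=\delta/4m$. Apply Lemma \ref{step} to $\phi=\1_A$. Translate the sets $S_i'$ into $U$, pass to the quotient $U/\F_pt$, and replace $\phi$ by its averages over the grids $\x+t\F_p^d$. We are again in the setting of the lemma, with $L$ replaced by $O_\delta(L)$.

If $n\ge L^{C}$, with $C=C(p,d,\delta)$, this can be done $m$ times. We obtain a subspace $K$ of dimension $m$ and a union of cosets of $K^d$ on which $A$ has density at least $\delta/2$. Theorem \ref{dhj}, applied in one of these cosets, gives $\x+t\F_p^d\subseteq A$ with $t\ne0$.

It remains to count. Let $n_1=L^{O_\delta(1)}$ be a dimension in which this argument works for relative density $\delta/2$ and factors of density $\delta e^{-L}/4d$. Let $H\subseteq G$ be a subspace of dimension $n_1$. The cosets of $H^d$ in which some $S_i$ has density below $\delta e^{-L}/4d$ contain at most $\frac\delta4\prod|S_i|$ points of $A$. Those in which $A$ has relative density below $\delta/2$ contain at most $\frac\delta2\prod|S_i|$. At least $\frac\delta4e^{-dL}p^{-dn_1}|G|^d$ cosets remain, and each supplies a pair $(\x,t)$ with $t\in H\setminus\{0\}$.

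A given $t\ne0$ lies in a random $H$ with probability at most $p^{n_1}/|G|$. So there are at least $\frac\delta4e^{-dL}p^{-(d+1)n_1}|G|^{d+1}$ pairs in all, and the theorem follows on increasing $C$. \qed

\begin{proof}[Proof of Corollary \ref{primes}]
The polynomials of degree less than $n$ form an $\F_p$-space of dimension at least $n$. In case (1), $S$ has density at least $n^{-2}$ in this space for all large $n$. In case (2) this holds for infinitely many $n$, since otherwise the series converges. In both cases Theorem \ref{main} applies for infinitely many $n$, with a fixed $\delta$ and $L=2\log n$, and the number of grids it provides tends to infinity.
\end{proof}

\appendix
\section{Quoted results and two standard lemmas}

\begin{thm}[Mili\'cevi\'c \cite{Mi2}]\label{inv}
Let $1\le j\le p-1$. If $g:G\to\mathbb C$ is $1$-bounded and $\|g\|_{U^{j+1}}\ge e^{-r}$, then $|\E\,g\,e(P)|\ge e^{-\poly(r)}$ for some polynomial $P$ of degree at most $j$.
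\end{thm}

\begin{thm}[Janzer \cite{Ja}, Mili\'cevi\'c \cite{Mi1}]\label{rank}
Let $1\le j\le p-1$ and $\deg P\le j$. Suppose that $\|e(P)\|_{U^j}\ge e^{-r}$, as is the case if $|\E\,e(P)|\ge e^{-r}$. Then
\[
P=\sum_{i\le\poly(r)}D_iD_i'+D'',
\]
where all of $D_i,D'_i,D''$ have degree less than $j$ and $\deg D_i+\deg D_i'\le j$. For $j=1$, $P$ is constant.
\end{thm}

This is the polynomial bound for partition rank in terms of analytic rank, applied to $d^jP$. Indeed the bias of $d^jP$ is $\|e(P)\|_{U^j}^{2^j}$, and the degree $j$ part of $P(x)$ is $d^jP(x,\dots,x)/j!$.

\begin{thm}[Schoen--Sisask {\cite[Theorem 3.2]{SS}}]\label{ap}
Let $X,Y,Z\subseteq G$, where $X,Y$ have density at least $e^{-r}$, and let $0<\eps<1$. There is a subspace $V$ of codimension at most $\poly(r+1/\eps)$ such that
\[
\big|\E_{x\in X,\,y\in Y}\big(\1_Z(x+y+v)-\1_Z(x+y)\big)\big|\le\eps\qquad\text{for all }v\in V.
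\]
\end{thm}

\begin{thm}[Furstenberg--Katznelson \cite{FK2}]\label{dhj}
There is $m=m(p,d,\delta)$ such that every subset of $(\F_p^m)^d$ of density at least $\delta$ contains a set $\x+t\F_p^d$ with $t\ne0$.
\end{thm}

This is the density Hales--Jewett theorem for the alphabet $\F_p^d$, with $t$ the indicator vector of the wildcard set. The next lemma is a Hahn--Banach decomposition in the manner of Gowers and Wolf \cite{GW}.

\begin{lem}\label{dec}
Let $1\le j\le s$ and $2\le r_1\le r_2$. Every $1$-bounded $g$ can be written as $\sum_{\deg Q\le j}c_Qe(Q)+g_1+g_2$, where
\[
\sum|c_Q|\le K=e^{\poly(r_2)},\quad\|g_1\|_1\le e^{-r_1},\quad\|g_2\|_\infty\le e^{r_1},\quad\|g_2\|_{U^{j+1}}\le e^{-r_2}.
\]
\end{lem}

\begin{proof}
The admissible values of each of the three summands form a compact convex set containing $0$. If $g$ is not in their sum, there is $\psi$ with $\operatorname{Re}\langle g,\psi\rangle>1$ and $\operatorname{Re}\langle\cdot,\psi\rangle\le1$ on all three sets. The first two sets give $|\langle e(Q),\psi\rangle|\le1/K$ and $\|\psi\|_\infty\le e^{r_1}$. For suitable $K$, Theorem \ref{inv} applied to $e^{-r_1}\psi$ gives $\|\psi\|_{U^{j+1}}\le e^{-r_2}$. So $\psi$ lies in the third set, whence $\|\psi\|_2\le1$. This contradicts $\operatorname{Re}\langle g,\psi\rangle>1$.
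\end{proof}

\begin{lem}\label{select}
Let $b_{l,Q}$ be $[0,1]$-valued random variables, and let $\sum_Q|c_{l,Q}|\le K$ for each $l\le\ell$. Suppose that on an event $E$ we have $\sum_Q|c_{l,Q}|b_{l,Q}\ge\theta>0$ for all $l$. Then there are $Q_1,\dots,Q_\ell$ such that $b_{l,Q_l}\ge\theta/2K$ for all $l$, on a subset of $E$ of relative measure at least $(\theta/2K)^\ell$.
\end{lem}

\begin{proof}
Choose the $Q_l$ independently, with probabilities proportional to $|c_{l,Q}|$. At each point of $E$, each choice succeeds with probability at least $\theta/2K$. Now average over $E$.
\end{proof}

\end{document}
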